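\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\allowdisplaybreaks

\begin{document}

\title{On the Limiting Behaviour of the Number of Nodal Domains\\ of Spherical Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the limit law of the number of nodal domains of isotropic Gaussian fields on the sphere whose multipoles lie in a dyadic band. We prove a Central Limit Theorem whenever no single multipole carries a positive fraction of the variance. This covers needlet fields, and monochromatic waves whose spectral window diverges arbitrarily slowly. For random spherical harmonics of degree $n$ we classify the possible limits. The count is asymptotically Gaussian if its variance grows faster than $n^2$. Otherwise the limit is the sum of a Gaussian and an independent series of chi-square variables, whose coefficients are given explicitly by the Hessian of the Nazarov--Sodin constant. The proofs use no unproved percolation estimate.
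\end{abstract}

\begin{itemize}
\item Keywords and Phrases: Spherical Random Fields, Nodal Domains, Central Limit Theorem, Wiener Chaos, Needlets, Random Spherical Harmonics
\item AMS Classification: 60G60; 60F05, 58J50, 33C55
\end{itemize}

\section{Introduction}

\subsection{Background and Notation}

Let $f_1,f_2,\dots$ be independent random spherical harmonics, that is, centred Gaussian fields on $S^2$ with $\E[f_\ell(x)f_\ell(y)]=P_\ell(\langle x,y\rangle)$, where $P_\ell$ is the Legendre polynomial. We consider the fields
\begin{equation}\label{field}
\beta_n(x)=\sum_{n/4\le \ell\le n}\sqrt{w_{n\ell}}\,f_\ell(x),\qquad w_{n\ell}\ge0,\quad \sum_\ell w_{n\ell}=1 .
\end{equation}
Three choices of weights are of special interest. For $n=2^{j+1}$ and $w_{n\ell}$ proportional to $b^2(\ell/2^j)(2\ell+1)C_\ell$, we get the needlet component, with window $b$, of a field with angular power spectrum $C_\ell$. For weights proportional to $2\ell+1$ on $n-\Delta_n<\ell\le n$, with $\Delta_n\to\infty$ and $\Delta_n=o(n)$, we get the monochromatic random waves of \cite{Zel,SW}. For $w_{nn}=1$ we get the harmonic $f_n$ itself.

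Local functionals of these fields are well understood. Cammarota and Marinucci \cite{CM} proved Central Limit Theorems for the needlet polyspectra $\int H_q(\beta_n)$, where $H_q$ is the Hermite polynomial, and summed them to treat excursion areas; see \cite{ST} for boundary lengths, and \cite{Wig,MRW} for the nodal length of $f_n$. All of this rests on explicit integral representations.

No such representation is available for the number $N_n$ of connected components of $\{\beta_n=0\}$. Almost surely these components are smooth loops, and there are $N_n+1$ nodal domains. We write $\sigma_n^2=\Var[N_n]$. The question of the distribution of the nodal count was raised by Blum, Gnutzmann and Smilansky \cite{BGS}, and the percolation model of Bogomolny and Schmit \cite{BS} predicts a mean and a variance of order $n^2$. Nazarov and Sodin established the law of large numbers \cite{NS09,NS16} and showed that $\sigma_n$ grows at least like a small power of $n$ \cite{NS20}. Further variance bounds, for plane waves, are in \cite{BMM1,BMM3}. Central Limit Theorems for component counts were obtained by Beliaev, McAuley and Muirhead \cite{BMM2} and by McAuley \cite{McA}, for a fixed Euclidean field with integrable covariance; see also \cite{MM} for the discrete free field. Monochromatic waves are far from this class, since locally their covariance decays like the inverse square root of the distance. To our knowledge no limit law for their number of nodal domains was known.

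\subsection{Statement of the main results}

Throughout, $\mathcal N$ is a standard Gaussian variable. Our first result needs no regularity of the weights and no rate in its hypothesis.

\begin{theorem}\label{T1}
If $\max_\ell w_{n\ell}\to0$, then $(N_n-\E N_n)/\sigma_n$ converges in law to $\mathcal N$.
\end{theorem}

For a single harmonic a new term appears. For even $k\ge2$, let $c_k(t)$ be the Nazarov--Sodin constant, i.e.\ the mean number of nodal loops per unit area, of the stationary Gaussian field on $\mathbb R^2$ with covariance
\[
\int_0^{2\pi}e^{i(x_1\cos\omega+x_2\sin\omega)}(1+t\cos k\omega)\frac{d\omega}{2\pi}.
\]
This function is continuous by a theorem of Kurlberg and Wigman \cite{KW}. We shall prove that
\begin{equation}\label{hess}
c_k(t)=c_k(0)+\tfrac12\nu_kt^2+o(t^2),\qquad t\to0,
\end{equation}
for some real numbers $\nu_k$. For even $J\ge2$ we set
\begin{equation}\label{lambda}
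\lambda_J=8\pi\sum_{k=2,4,\dots,J}p_{Jk}\,\nu_k,\qquad p_{Jk}=4^{-J}\binom{J+k}{(J+k)/2}\binom{J-k}{(J-k)/2}.
\end{equation}

\begin{theorem}\label{T2}
Let $\beta_n=f_n$, and let $n\to\infty$ along any sequence for which $\sigma_n/n\to\sigma\in[0,\infty]$.
\begin{itemize}
\item[(i)] If $\sigma=\infty$, then $(N_n-\E N_n)/\sigma_n$ converges in law to $\mathcal N$.
\item[(ii)] If $\sigma<\infty$, then $b^2:=\sigma^2-2\sum_J(2J+1)\lambda_J^2$ is strictly positive, and
\[
\frac{N_n-\E N_n}{n}\ \longrightarrow\ b\,\mathcal N+\sum_{J=2,4,\dots}\lambda_J\big(\chi^2_{2J+1}-(2J+1)\big)
\]
in law, where $\mathcal N$ and the chi-square variables are independent.
\end{itemize}
\end{theorem}

We do not decide which alternative occurs, so the Central Limit Theorem for a single harmonic remains conditional. Theorem \ref{T2} ties it to the \emph{mean} nodal count in two ways. First, it holds if all the $\nu_k$ are nonpositive, for instance if the isotropic wave is a local maximum of the Nazarov--Sodin constant among monochromatic waves. Indeed $p_{Jk}\sim2/(\pi J)$, so in that case either all $\lambda_J$ vanish or (ii) is impossible. Second, if $\sigma_n^2=O(n^2)$, as predicted in \cite{BS}, then the nodal count is \emph{not} asymptotically Gaussian unless every $\nu_k$ vanishes.

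The proofs follow the plan of \cite{CM}: we study each chaotic component and then control the tail of the expansion. Three obstacles arise. The count is not local; in Section \ref{S3} we show that only $O(r^{6/7})$ nodal lines of diameter at least $r$ meet a ball of radius $r$. The errors must be compared with $\sigma_n$; in Section \ref{S4} we show that $\sigma_n\ge cn$. Finally, we have no matching upper bound on $\sigma_n$, and we cannot show that the tail of the expansion is small. We prove instead that it is \emph{Gaussian}, whatever its size, using the general Proposition \ref{QV}. The chaotic components are treated in Section \ref{S5} and the theorems are proved in Section \ref{S6}.

We always take $n$ large. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

\section{Wiener chaos and averages of Gaussian functionals}\label{S2}

Let $\HH_\ell$ be the space of real spherical harmonics of degree $\ell$, normed so that $f_\ell$ is a standard Gaussian vector. Then $f=(f_\ell)$ is standard Gaussian in $\HH=\bigoplus_\ell\HH_\ell$, the sum being over the multipoles in \eqref{field}. We write $\Pi_V$ for the orthogonal projection on $V\subset\HH$.

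We refer to \cite{NP} for the following facts. A square integrable function of $f$ has an orthogonal expansion $X=\sum_qX[q]$, where $X[q]=I_q(A)$ for a symmetric tensor $A\in\HH^{\otimes q}$, and $\|X[q]\|_2^2=q!\|A\|^2$. For unit vectors, $I_q(e^{\otimes q})=H_q(\langle f,e\rangle)$. Conditioning on $\Pi_Vf$ replaces $A$ by $\Pi_V^{\otimes q}A$. The Ornstein--Uhlenbeck operator $T_tX=\sum t^qX[q]$, $0\le t\le1$, is a contraction of every $L^p$.

Let $\|A\|_{(k)}=\|A\|_{(q-k)}$ be the norm of $A$ as an operator from $\HH^{\otimes k}$ to $\HH^{\otimes(q-k)}$. The contractions of $A$ satisfy $\|A\otimes_kA\|\le\|A\|_{(k)}\|A\|$. Hence the theorems of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP} give the following.

\begin{proposition}\label{FMT}
Consider finitely many sequences $I_q(A_n)$, of fixed orders $q\ge2$, whose covariances converge. If for each of them $\|A_n\|_{(k)}\to0$ for $1\le k<q$, then they converge jointly to a Gaussian vector with the limiting covariances.
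\end{proposition}

By Schur's lemma, a symmetric operator on $\HH$ that commutes with rotations acts on each $\HH_\ell$ as a scalar, equal to its trace on $\HH_\ell$ divided by $2\ell+1$. Applying this to $A\otimes_{q-1}A$, we get
\begin{equation}\label{schur}
\|A\|_{(1)}\le Cn^{-1/2}\|A\|\qquad\text{if $A$ is rotation invariant.}
\end{equation}

The next lemma is a Gaussian version of the revealment inequality of Schramm and Steif \cite{SS}.

\begin{lemma}\label{query}
Suppose that $\Phi$ is determined by the values of at most $m$ linear functionals of $f$, each chosen in terms of the previous values. Then for $q\ge1$
\[
|\E[\Phi\, I_q(A)]|\le C_q\sqrt m\,\|A\|_{(1)}\|\Phi\|_2 .
\]
\end{lemma}

\begin{proof}
Let $V$ be the random span of the functionals and $\mathcal F$ the $\sigma$-field of their values. Given $\mathcal F$, the vector $\Pi_{V^\perp}f$ is standard Gaussian in $V^\perp$, and the top chaos of $I_q(A)$ in this vector has kernel $\Pi_{V^\perp}^{\otimes q}A$. Therefore
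\[
\|\E[I_q(A)|\mathcal F]\|_2^2\le q!\,\E\big[\|A\|^2-\|\Pi_{V^\perp}^{\otimes q}A\|^2\big]\le q\,q!\,\E\|(\Pi_V\otimes I)A\|^2\le q\,q!\,m\|A\|_{(1)}^2.\qedhere
\]
\end{proof}

Now write $f=W_1$, with $W$ a Brownian motion in $\HH$. For $0<h\le1/4$, let $Q_h(X)$ be the quadratic variation of the martingale $\E[X|W_t]$ over $[1-2h,1-h]$.

\begin{proposition}\label{QV}
Let $m$ be a finite measure on a set of indices $a$. Let $V_a\subset\HH$ be subspaces whose projections $\Pi_a$ preserve every $\HH_\ell$. Assume that the image of $m$ under $a\mapsto V_a$ is rotation invariant, and that $\int\Pi_a\,dm\le\Lambda I$. Let $X=\int X_a\,dm$, where $X_a$ is a function of $\Pi_af$ with $|X_a|\le1$. Then, with $\Lambda_h=\Lambda\log(1/h)$,
\[
\E|Q_h(X)-\E Q_h(X)|\le C\Lambda_h^{1/2}(\E Q_h(X))^{3/4}+C\Lambda_h^2 .
\]
\end{proposition}

This plays the role of a second order Poincar\'e inequality \cite{Cha}, but it requires no smoothness of the $X_a$.

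\begin{proof}
\emph{Step 1.} Let $U(y)=\int U_a(y)\,dm$, where $U_a$ is any measurable function of $\Pi_ay$ with values in the unit ball of $V_a$. Put $\Psi(y)=\Lambda^2+\E\|U(y+f)\|^2$. We claim that
\begin{equation}\label{glaeser}
\|\nabla\Psi\|\le C\Lambda^{1/2}\Psi^{3/4}.
\end{equation}

We first bound $\partial_v^2\Psi(y)$ for a unit vector $v$. The hypotheses are invariant under translation, so we take $y=0$. Put $v_a=\Pi_av$, $D_{ab}=\Pi_{V_a+V_b}-\Pi_a-\Pi_b$ and $e_{ab}=D_{ab}v$. Within each $\HH_\ell$,
\[
\tr D_{ab}^2=\dim(V_a+V_b)-\dim V_a-\dim V_b+2\tr\Pi_a\Pi_b\le2\tr\Pi_a\Pi_b .
\]
So Schur's lemma gives $\iint\|e_{ab}\|^2\le2\Lambda^2$; here and below all integrals are with respect to $m$. We also have $\int\|v_a\|^2\le\Lambda$ and, by duality, $\|\int u_a\|^2\le\Lambda\int\|u_a\|^2$ whenever $u_a\in V_a$.

Write $[u,u']=\langle f,u\rangle\langle f,u'\rangle-\langle u,u'\rangle$, which has $L^2$ norm at most $\sqrt2\|u\|\|u'\|$. Since $\langle U_a,U_b\rangle$ depends only on $\Pi_{V_a+V_b}f$,
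\[
\partial_v^2\Psi(0)=\iint\E\big([v_a+v_b+e_{ab},\,v_a+v_b+e_{ab}]\,\langle U_a,U_b\rangle\big).
\]
Expanding the bracket, and using the symmetry in $a,b$, we are left with four terms:
\begin{align*}
\iint\E\big([v_a,v_a]\langle U_a,U_b\rangle\big)&=\int\E\big([v_a,v_a]\langle U_a,U\rangle\big)\le\sqrt2\,\Lambda\Psi(0)^{1/2},\\
\iint\E\big([v_a,v_b]\langle U_a,U_b\rangle\big)&=\E\Big\|\int\langle f,v_a\rangle U_a\Big\|^2-\E\Big\|\int v_a\otimes U_a\Big\|^2\le\Lambda^2,\\
\iint\E\big([v_a,e_{ab}]\langle U_a,U_b\rangle\big)&\le C\Big(\iint\|e_{ab}\|^2\Big)^{1/2}\Big(\iint\|v_a\|^2\,\E\|\Pi_bU_a\|^2\Big)^{1/2}\le C\Lambda^2,\\
\iint\E\big([e_{ab},e_{ab}]\langle U_a,U_b\rangle\big)&\le C\Lambda^2 .
\end{align*}
Thus $\Psi''\le C_1\Lambda\Psi^{1/2}$ along every line.

We now use positivity, as in Glaeser's inequality \cite{Gla}. Orient the line so that $\Psi'\le0$ at a given point. The function $\Psi'^2-\frac43C_1\Lambda\Psi^{3/2}$ is nondecreasing as long as $\Psi'<0$. If it were positive at that point, $\Psi'$ would stay below a negative constant and $\Psi$ would become negative. This proves \eqref{glaeser}.

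\emph{Step 2.} By It\^o's formula,
\[
Q_h(X)=\int_{1-2h}^{1-h}\|U^t(W_t)\|^2\frac{dt}{1-t},\qquad U^t(y)=\int\E\big[X_a(y+\sqrt{1-t}\,f)\,\Pi_af\big]\,dm .
\]
The map $U^t$ has the form considered in Step 1. One Gaussian integration by parts shows that it is $C\Lambda h^{-1/2}$-Lipschitz. Fix $t$, and for $u\le t$ let $Y_u=\Lambda^2+\E[\|U^t(W_t)\|^2|W_u]$. We apply \eqref{glaeser} to $U^t(\sqrt{t-u}\,\cdot)$ if $t-u\ge h$, and the Lipschitz bound otherwise. This gives
\[
d\langle Y\rangle_u\le C\Lambda\,Y_u^{3/2}\frac{du}{t-u+h}.
\]
Since $\E Y_u^{3/2}\le(\E Y_u^2)^{3/4}$, integration yields $(\E Y_t^2)^{1/4}\le Y_0^{1/2}+C\Lambda_h$. Hence $\Var[Y_t]\le C\Lambda_h(Y_0^{1/2}+\Lambda_h)^3$. We conclude by taking square roots, integrating in $t$ and using Jensen's inequality.
\end{proof}

\section{Band-limited fields and their nodal lines}\label{S3}

From now on we work on the sphere $S$ of radius $n$, with geodesic distance $d$, balls $B(x,r)$ and area element $dx$. All radii are at most $Cn$. As each $f_\ell$ is even or odd, we also use $d_*(x,y)=\min\{d(x,y),d(x,-y)\}$ and its balls $B_*(x,r)$. For $v=(v_\ell)\in\HH$ we put
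\[
v(x)=\sum_\ell\sqrt{w_{n\ell}}\,v_\ell(x/n)=\langle v,K_x\rangle,\qquad \mathbf v(x)=\Big(\sum_\ell v_\ell(x/n)^2\Big)^{1/2}\ge|v(x)| .
\]
Thus $f(x)=\beta_n(x/n)$ and $\|K_x\|=1$. We write $Z(f)$ for the zero set and $N=N_n$. Let $V_{x,r}=V_{-x,r}$ be the subspace of $\HH$ spanned by the harmonics $Y_{\ell m}$ with pole $x$ and $|m|\le r$, and let $\Pi_{x,r}$ be its projection.

\begin{lemma}\label{loc}
For $r,s\ge1$ and $v\in\HH$ the following hold.
\begin{itemize}
\item[(a)] $\|(I-\Pi_{x,s})\Pi_{y,r}\|\le Ce^{-cs}$ if $s\ge C(r+d_*(x,y))$.
\item[(b)] $\int_{B(x,r)}\mathbf v^2\le Cr\|v\|^2$ and $\int_S\mathbf v^6\le C\|v\|^6$.
\item[(c)] $\|\Pi_{x,r}v\|^2\le Cr^{-1}\int_{B(x,Cr)}\mathbf v^2$.
\item[(d)] $\|\Pi_{x,r}\Pi_{y,s}\|^2\le Crs/(1+d_*(x,y))$.
\item[(e)] $\int_S\Pi_{x,r}\,dx\le Cnr\,I$.
\end{itemize}
\end{lemma}

\begin{proof}
The rotation taking $x$ to $y$ along a geodesic acts on $\HH$ as $e^{\mathcal R}$, where $\|\mathcal R\|\le d(x,y)$ and $\mathcal R$ changes $|m|$ by at most one. The exponential series gives (a). For each $\ell$, part (b) is the rescaled form of Sogge's bounds $\|v_\ell\|_{L^2(B)}^2\le C\varrho\|v_\ell\|_{L^2}^2$, for caps $B$ of radius $\varrho\ge c/\ell$, and $\|v_\ell\|_{L^6}\le C\ell^{1/6}\|v_\ell\|_{L^2}$ \cite{So1,So2}. We sum over $\ell$ by Minkowski's inequality. Part (e) is Schur's lemma.

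Parts (c) and (d) are trivial for $r\ge cn$. For $|m|\le r\le cn$, the function $u=\sqrt{\sin\theta}\,Y_{\ell m}(\theta,0)$, in the usual normalization, solves $u''+Qu=0$ with $Q=(\ell+\frac12)^2-(m^2-\frac14)/\sin^2\theta$. On $[Cr/n,\pi/2]$, $Q$ is monotone and of order $n^2$. The logarithmic derivative of $u^2+u'^2/Q$ is at most $|Q'|/Q$ in absolute value. So this quantity is comparable to its value at $\pi/2$, which is of order one by the explicit equatorial values and Stirling's formula. The lower bound, with the orthogonality of different $m$ on caps, gives (c). The upper bound gives $\mathbf v(y)^2\le Cr\|v\|^2/(1+d_*(x,y))$ for $v\in V_{x,r}$. Inserting this in (c) at $y$ gives (d).
\end{proof}

The exponential series also shows that the Taylor polynomial of degree $D$ of $f\circ\exp_x$ depends only on $\Pi_{x,D}f$. On a ball of fixed radius, the $C^3$ norm of the remainder is at most $C^D/D!$ in $L^2(\PP)$. The rotation vector fields divided by $n$ are contractions of $\HH$ and span the tangent planes. So, by Sobolev's inequality, the $C^3$ norm of $f$ on a ball of fixed radius has uniform Gaussian tails, and (b) gives
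\begin{equation}\label{cells}
\sum_B\|v\|^2_{C^1(B)}\le Cr\|v\|^2 .
\end{equation}
Here $B$ runs over the \emph{cells} of a ball of radius $Cr$, that is, unit balls covering it with bounded overlap.

The next lemma is a form of the stability principle of \cite{NS09}.

\begin{lemma}\label{flow}
Let $F,h$ be smooth. Suppose that on an open set $O$ we have $|F|+|\nabla F|>0$ and $|h|+|\nabla h|\le a(|F|+|\nabla F|)$, with $a\le1/10$. Then, at distance more than $2a$ from $O^c$, a flow carries $Z(F)$ into $Z(F+h)$ and its inverse carries $Z(F+h)$ into $Z(F)$. It moves points by at most $2a$ and fixes the common zeros. In particular it takes loops to loops and disjoint arcs to disjoint arcs.
\end{lemma}

\begin{proof}
At a zero of $F_t=F+th$, $0\le t\le1$, we have $|F|\le|h|$, hence $|\nabla F_t|\ge(1-a)(|F|+|\nabla F|)$. Use the flow of $-h\nabla F_t/|\nabla F_t|^2$.
\end{proof}

Let $\mu(B)=\inf_B(|f|+|\nabla f|)$. Let $\kappa(x)$ be the number of nodal loops in $B(x,10)$, plus the maximal number of disjoint nodal arcs of diameter at least $1/10$ in that ball.

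\begin{lemma}\label{reg}
Let $B,B'$ be balls of bounded radius with $d_*(B,B')\ge c$, and let $\lambda\le1/2$. Then
\[
\PP(\mu(B)\le\lambda)\le C\lambda\log^3\tfrac1\lambda,\qquad \PP(\mu(B)\le\lambda,\ \mu(B')\le\lambda)\le C\lambda^2\log^6\tfrac1\lambda,\qquad\PP(\kappa(x)>t)\le Ce^{-t^c}.
\]
\end{lemma}

\begin{proof}
The vector $(f,\nabla f)$ at one point has a uniformly bounded density. So does this vector at two points with $d_*\ge c$. It suffices to check this for a single $f_\ell$. For large $d_*$ it follows from Lemma \ref{loc}(d). For bounded $d_*$ it follows from parity and local convergence to the random plane wave, because exponentials $e^{i\langle\xi,x_j\rangle}$ with distinct $x_j$ and affine coefficients are linearly independent on a circle.

The first two bounds follow by taking a net of mesh $\lambda$, on the event that the $C^2$ norm is at most $\log(1/\lambda)$. For the third, outside an event of probability $Ce^{-cD}$, Lemma \ref{flow} applies with $a=1/100$ to $f$ and its Taylor polynomial of degree $D$. A real plane curve of degree $D$ has $O(D^2)$ components, and length $O(D)$ in a fixed disc. Hence $\kappa(x)\le CD^2$ outside that event.
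\end{proof}

Let $\mathcal A(x,r)$ be the maximal number of disjoint nodal arcs of diameter at least $r$ in $B(x,3r)$. It bounds the number of loops of diameter at least $r$ that meet $B(x,r)$. Counting length gives $\E\mathcal A(x,r)\le Cr$, and we need a power saving. We fix $\delta=1/7$.

\begin{proposition}\label{cross}
For all $p<\infty$ and $r\ge1$, we have $\|\mathcal A(x,r)\|_p\le C_pr^{1-\delta}$.
\end{proposition}

\begin{proof}
By covering, we may assume that $r/n$ is as small as we like.

\emph{Step 1: rectangles.} In normal coordinates at $x$, take a rectangle centred at the origin, longer than it is wide, with sides at most $2r$. Let $X$ be the maximal number of disjoint nodal arcs crossing it lengthwise. Let $X'$ be the same number for the rectangle turned by a right angle; it has the same law. We show that $\PP(X>r^{6/7})=O(r^{-p})$ for every $p$.

Put $\tau=r^{1/100}$ and $\lambda=r^{-1/3}$, and suppose that $\PP(X>r^{6/7})\ge2r^{-p}$ for a large $r$. Let $\mathcal G$ be the event that $\kappa\le\tau$ at the centres of all cells of $B(x,3r)$. By Lemma \ref{reg}, each of the events
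\[
\{X>r^{6/7}\}\cap\mathcal G,\qquad\{X'>r^{6/7}\}\cap\mathcal G,\qquad\{\mu(B)\le\lambda\text{ for at most }\tau\lambda r^2\text{ cells}\}
\]
has probability at least $r^{-p}$. By Gaussian concentration, their $\tau$-neighbourhoods in $\HH$ have a common point. So they contain elements $v,v',v''$, respectively, at mutual distance at most $2\tau$.

Call a cell bad if $\mu\le\lambda$ there for $v''$, or if $v-v''$ or $v'-v''$ has $C^1$ norm above $\lambda/100$ there, or if it meets the boundary of either rectangle. By \eqref{cells}, the number of bad cells is at most
\[
\tau\lambda r^2+Cr\tau^2\lambda^{-2}+Cr\le C\tau^2r^{5/3}.
\]
Lemma \ref{flow} applies to $v$ and $v'$ outside the bad cells.

Each crossing arc $\gamma$ of $v$ meets each crossing arc $\gamma'$ of $v'$. Starting from a common point, follow $\gamma$ until it first comes within distance $2$ of a bad cell. The flow takes this piece of $\gamma$ to a path in the regular part of $Z(v')$ which starts on $\gamma'$ and avoids its endpoints. That path stays in $\gamma'$. So $\gamma$ and $\gamma'$ both pass within distance $3$ of one bad cell. Each cell serves at most $\tau^2$ pairs, whence $r^{12/7}\le C\tau^4r^{5/3}$. This is false for large $r$.

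Since $X$ is at most the sum of $\kappa$ over the cells, we obtain $\|X\|_p\le C_pr^{6/7}$.

\emph{Step 2: general arcs.} Shorten the arcs counted by $\mathcal A(x,r)$ to diameter $r$. Cut each one successively into pieces of diameter $r/10$, the last piece being possibly smaller. An arc with more than $2M$ pieces contains $M$ disjoint arcs of diameter $r/10$. The number of such arcs is therefore at most $M^{-1}\sum_{i\le C_1}\mathcal A(x_i,r/10)$, for suitable points $x_i$ and an absolute constant $C_1$. We fix $M=C_1$.

Consider any other arc, in normal coordinates; we may assume their distortion is negligible compared with $1/M$. Choose a subarc $\alpha$ maximizing $\diam\alpha-rk(\alpha)/(20M)$, where $k(\alpha)$ counts the cut points in its interior. Then $\diam\alpha\ge0.9r$. We may assume that the endpoints of $\alpha$ realize its diameter, and we call their direction horizontal. Let $\alpha'$ be the subarc between a highest and a lowest point of $\alpha$. If $k(\alpha')<k(\alpha)$, then by maximality the height of $\alpha$ is at most $\diam\alpha-r/(20M)$. If $k(\alpha')=k(\alpha)$, the endpoints of $\alpha'$ are within $r/10$ of those of $\alpha$, and the height is at most $r/5$.

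In both cases $\alpha$ crosses lengthwise a rectangle whose length exceeds its width by $r/(20M)$. It therefore contains a crossing of one of a bounded number of fixed rectangles as in Step 1. Thus $\|\mathcal A(x,r)\|_p\le\|\mathcal A(x,r/10)\|_p+C_pr^{6/7}$. We iterate, using Lemma \ref{reg} for bounded $r$.
\end{proof}

We now split $N$ according to scale. Let $\psi(t)=\min\{1,(2-t)_+\}$. For dyadic $r\ge1$, with sums over nodal loops $\gamma$, define
\begin{gather*}
\phi_r(x,\gamma)=\frac{r^2\psi(d(x,\gamma)/r)}{\int_S\psi(d(y,\gamma)/r)\,dy},\qquad G_r^\le(x)=\sum_\gamma\psi\Big(\frac{\diam\gamma}r\Big)\phi_r(x,\gamma),\\
G_r(x)=\sum_\gamma\Big[\psi\Big(\frac{\diam\gamma}r\Big)-\psi\Big(\frac{2\diam\gamma}r\Big)\Big]\phi_r(x,\gamma)\quad(r\ge2),\qquad G_1=G_1^\le .
\end{gather*}
For any dyadic $\rho\le n$ we have
\begin{equation}\label{split}
N=\rho^{-2}\int_SG_\rho^\le(x)\,dx+\sum_{\rho<r<2\pi n}r^{-2}\int_SG_r(x)\,dx .
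\end{equation}
Only loops in $B(x,4r)$ contribute to $G_r(x)$ and $G_r^\le(x)$. Their weights are bounded, and are $C/r$-Lipschitz for the Hausdorff distance. By Proposition \ref{cross} and Lemma \ref{reg},
\[
\|G_r(x)\|_p\le C_pr^{1-\delta},\qquad\|G_r^\le(x)\|_p\le C_pr^2 .
\]

Let $G$ be either of these functionals. Let $f,f'$ be two fields satisfying the first and third bounds of Lemma \ref{reg}. Then
\begin{equation}\label{stab}
\E\|f-f'\|^2_{C^1(B(x,5r))}\le\vartheta^2\le1\quad\Longrightarrow\quad\|G(f)-G(f')\|_2\le Cr^3\vartheta^c .
\end{equation}
To see this, apply Lemma \ref{flow} on the event that $\mu(B(x,5r))\ge\vartheta^{1/3}$ and $\|f-f'\|_{C^1}\le\vartheta^{2/3}$, and H\"older's inequality on its complement.

Let $E_s$ denote conditional expectation given $\Pi_{x,s}f$, and let $C_0$ be a large power of two. Put $D_{C_0r}G=E_{C_0r}G$, and $D_sG=E_sG-E_{s/2}G$ for dyadic $s>C_0r$. Resampling $(I-\Pi_{x,s})f$ and using \eqref{stab} with Lemma \ref{loc}(a), we find
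\begin{equation}\label{quasi}
G=\sum_{s\ge C_0r}D_sG,\qquad\|D_sG\|_2\le Ce^{-cs}\quad(s>C_0r).
\end{equation}

Finally, we introduce the seminorm
\[
|X|_h^2=\sum_q\big(1-(1-2h)^q\big)\|X[q]\|_2^2=\tfrac12\E(X(f)-X(f'))^2,
\]
where $f'$ is a copy of $f$ with correlation $1-2h$. Note that $\E Q_h(X)\le|X|_h^2$.

\begin{proposition}\label{dec}
For dyadic $s$, let $\Gamma_s(x)=\sum_{r\le s/C_0}(s/r)^2D_sG_r(x)$. Then
\[
N=\sum_{s\le Cn}s^{-2}\int_S\Gamma_s(x)\,dx .
\]
Each $\Gamma_s(x)$ is an even function of $\Pi_{x,s}f$, and $\|\Gamma_s(x)\|_p\le C_ps^{1-\delta}$, $|\Gamma_s(x)|_h\le Cs^Ch^c$.
\end{proposition}

\begin{proof}
The identity is \eqref{split} with $\rho=1$. The $L^p$ bound follows by interpolating \eqref{quasi} with the moment bounds on $G_r$. The last bound follows from \eqref{stab}, since $E_s$ does not increase $|\cdot|_h$.
\end{proof}

\section{On the variance of $N_n$}\label{S4}

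The error terms in Section \ref{S6} are small compared with $n$, so we need the following bound.

\begin{proposition}\label{lower}
For any sequence of weights, $\liminf_nn^{-2}\sum_{q\ge6}\|N[q]\|_2^2>0$. In particular $\sigma_n\ge cn$.
\end{proposition}

As in \cite{NS20}, we add a small independent field and look at saddles that are nearly at level zero. We correlate $N$ with a test variable attached to those saddles that lie on a small figure eight. The difficulty is to show that long loops do not cancel this correlation. We do so by exploring them one at a time, in the spirit of \cite{AKN}.

It suffices to work along a subsequence on which $\sum_\ell w_{n\ell}\delta_{\ell/n}$ converges weakly and $\sum_\ell(-1)^\ell w_{n\ell}$ converges to some $\varrho$. Put $\eta=\delta/10$. We choose a large odd integer $q$, then a small $\eps$, and then let $n\to\infty$. Constants may depend on $q$ but not on $\eps$. Let $\rho$ be dyadic and comparable to $\eps^{-1+2\eta}$, and set
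\[
\rho_1=\eps^{-\eta}\rho,\qquad R=\eps^{-4/\delta},\qquad\theta=\eps^{\eta/4},\qquad L=\log(1/\eps).
\]
We write $X\lesssim Y$ for $X\le CL^CY$. A quantity is \emph{negligible} if it is $O(\eps^p)$ for all $p$. Let $g$ be an independent copy of $f$. In this section $N$ and $G_r$ are evaluated at $F=f+\eps g$, a multiple of a standard Gaussian vector.

Fix a small $c_0>0$. Take a maximal $c_0$-separated net in $S$, and a uniformly smooth partition of unity subordinate to the balls of radius $2c_0$ about its points. A point $x$ of the net is \emph{unstable} if $\mu(B(x,2c_0))\le\eps L^2$ for the field $f$. Let $\mathcal U$ be a maximal set of unstable points that is $10c_0$-separated for $d_*$. Assign each unstable point to a $d_*$-nearest $u\in\mathcal U$. Let $\chi_u$ be the sum of the partition functions assigned to $u$, and $S_u\subset B_*(u,12c_0)$ its support. All choices are made measurably in $f$.

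Near each of $\pm u$, let $g_u$ be the Taylor polynomial of $g$ of degree $D=\lceil L^2\rceil$ at that point. It is a function of $\Pi_{E_u}g$, for a subspace $E_u\subset V_{u,D}$ of dimension $\lesssim1$. Define
\[
\tilde F=f+\eps\sum_{u\in\mathcal U}\chi_ug_u .
\]

\begin{lemma}\label{sur}
Let $\rho\le r\le R$, and let $G$ be $G_r(x)$ or $G_r^\le(x)$. There is an event $\mathcal G$, whose complement has negligible probability, on which $\kappa\lesssim1$ for $F$ throughout $B_*(x,6r)$, and Lemma \ref{flow} applies there to $F$ and $\tilde F$ with $a\le C/L$. Moreover $\E[|G(F)-G(\tilde F)|;\mathcal G]\lesssim\eps r$.
\end{lemma}

\begin{proof}
On $\mathcal G$ we require, in $B_*(x,7r)$, that $\kappa\le L^C$, that $\|g\|_{C^3}\le L$, that $|F|+|\nabla F|\ge e^{-D/2}$, and that the Taylor remainders are at most $e^{-D}$ in $C^3$. Then $h=\tilde F-F$ satisfies $|h|+|\nabla h|\le C\eps L$. Where $|f|+|\nabla f|<\eps L^2$ we have $\sum\chi_u=1$, so $|h|+|\nabla h|\le Ce^{-D}$. Elsewhere $|F|+|\nabla F|\ge\eps L^2/2$. This gives $a\le C/L$.

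In a cell $B$, the flow moves points by at most $C\min\{1,\eps L/\mu(2B)\}$, where $\mu$ refers to $F$. By Lemma \ref{reg} this has mean $\lesssim\eps$. There are $O(r^2)$ cells, each meets $\lesssim1$ loops, and the weights are $C/r$-Lipschitz.
\end{proof}

Let $\Sigma_u$ be the union of $S_u$ and the components of $Z(f)$ that meet it. Call $u$ \emph{isolated} if $\Sigma_u\subset B_*(u,100)$ and $\Sigma_u$ meets no other support $S_{u'}$. In that case $Z(\tilde F)\cap\Sigma_u$ is a union of components of $Z(\tilde F)$. Given $f$, it depends only on $g_u$, while the rest of $Z(\tilde F)$ does not depend on $g_u$. Let $\mathcal L_u$ be the set of these components if they are regular loops and number at most $1/\eps$; otherwise let $\mathcal L_u$ be empty. Put $n_u=|\mathcal L_u|$.

Call $u$ \emph{active} if it is isolated, $\E[n_u^2|f]\le20$, and there is a unit vector $e_u\in E_u$ with
\[
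\E[n_uI_q(e_u^{\otimes q})|f]\ge b_q:=|H_{q-1}(0)|/10>0 .
\]
Here and in the rest of this section, $I_q$ refers to $g$.

\begin{lemma}\label{active}
If $c_0$ is small enough, each ball $B_*(x,1)$ contains an active point with probability at least $c\eps$.
\end{lemma}

\begin{proof}
By linear independence of exponentials, there is an even trigonometric polynomial $v$, with frequencies of modulus $\sqrt2$, which vanishes at $0$ and equals $-1$ at the six other corners of $[0,\pi]^2\cup[-\pi,0]^2$. For small $t>0$, the function $\sin x_1\sin x_2+tv$ has a nodal component which is a figure eight, singular only at a nondegenerate saddle at $0$. Dilate this function so that its wavenumber lies in the support of $\lim\sum w_{n\ell}\delta_{\ell/n}$, and call the result $u_0$. Its frequencies lie in the spectrum of the planar limit of $f\circ\exp_x$, so $u_0$ is in the support of the law of that limit \cite[Appendix A]{NS16}.

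Choose $c_0$ so that the closed $100c_0$-neighbourhood $O$ of the figure eight contains no other zero or critical point of $u_0$. A function close enough to $u_0$ in $C^2(O)$ has a single critical point $y$ in $O$, within $c_0$ of the origin. Its zeros in $O$ are within $c_0$ of the figure eight. They form one loop or two, according as the critical value is positive or negative.

The event that $f\circ\exp_x$ is this close to $u_0$ and $|f(y)|\le c_1\eps$ has probability at least $c\eps$, for any fixed $c_1>0$. Indeed, write $f=f^\perp+\xi K_x$. With probability at least $c$, the part $f^\perp$ is much closer to $u_0$ than required. The critical value then changes sign as $\xi$ crosses a small fixed interval, and its derivative $\langle K_x,K_y\rangle$ lies in $[\frac12,1]$.

Suppose first that $|\varrho|<1$. The even and odd parts of $f$ are independent, with variances bounded below. So $(f,\nabla f)$ at a point near $x$ and a point near $-x$ has a bounded joint density, and the second bound of Lemma \ref{reg} also holds for antipodal balls. Discarding an event of probability $\lesssim\eps^2$, we may assume there is no unstable point in $B(-x,100)$. The unstable points within $50c_0$ of the figure eight then form a nonempty set within $3c_0$ of $y$. They are all assigned to one $u$, which is isolated, and $\chi_u(y)=1$.

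Outside an event of negligible conditional probability, $\tilde F$ is also close to $u_0$, and its critical value is $f(y)+\eps g_u(y)+O(\eps^2L^2)$. The variance of $g_u(y)$ is $1+o(1)$ as $\eps\to0$. We also have
\[
\E[1_{\{\mathcal N>t\}}H_q(\mathcal N)]=H_{q-1}(t)e^{-t^2/2}/\sqrt{2\pi}.
\]
So $u$ is active if $c_1$ is small, with $e_u$ representing a multiple of $g_u(y)$.

Suppose now that $\varrho=\pm1$. As $n\to\infty$, $f(-\,\cdot)-\varrho f$ and $g(-\,\cdot)-\varrho g$ tend to zero near $x$, in $C^2$ and in probability. So we may assume that the same picture appears near $-x$, up to an error $\eps^2$. The unstable points there are assigned to the same $u$, which is again isolated. The number $n_u$ is doubled outside an event of conditional probability $o(1)$, and exceeds $4$ with conditional probability at most $\eps^3$. The conclusion is unchanged.
\end{proof}

We next replace the vectors $e_u$ by nearby vectors that satisfy a Bessel inequality. Choose at least $cn^2/\rho_1^2$ points $z\in S$ that are $100\rho_1$-separated for $d_*$. Let $\mathcal U_z=\mathcal U\cap B_*(z,10\rho_1)$, and let $E^z$ be the span of the spaces $E_u$ for the \emph{inactive} $u\in\mathcal U_z$. Put $\Pi_z=\Pi_{z,C\rho_1}$, with $C$ large.

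\begin{lemma}\label{vectors}
There are $f$-measurable sets $Y_z\subset B_*(z,\rho_1)$ of active points with $\E|Y_z|\ge c\eps\rho_1^2$, and vectors $k_u=\Pi_zk_u$, $u\in Y_z$, such that
\[
\|k_u-e_u\|\le\theta,\qquad\|\Pi_{E^z}k_u\|\le\theta,\qquad d_*(u,\mathcal U\setminus\{u\})\ge\eps^{-1/4},
\]
and $\sum_{u\in Y_z}\langle v,k_u\rangle^2\le\|\Pi_zv\|^2$ for all $v\in\HH$.
\end{lemma}

\begin{proof}
Let $\iota$ be the addition map from the external direct sum $\bigoplus_{u\in\mathcal U_z}E_u$ to $\HH$, and let $M=\Pi_z\iota$. By Lemma \ref{loc}(a), $M-\iota$ is negligible. Put $\Delta=1+\|M^*M-I\|_{HS}^2$. Lemmas \ref{loc}(d) and \ref{reg}, summed over pairs of net points, give $\E\Delta\lesssim\eps^2\rho_1^3$.

Let $\Theta$ be the partial isometry in the polar decomposition of $M$. Since $|s-1|\le|s^2-1|$ for $s\ge0$, we have $\|\Theta-\iota\|_{HS}^2\le C\Delta$ and $\dim\ker\Theta\le\Delta$. For active $u$ set $k_u=\Theta e_u$. The Bessel inequality holds because $\|\Theta\|\le1$, and $\sum\|k_u-e_u\|^2\le C\Delta$.

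Let $e_1,\dots,e_m$ be an orthonormal basis of the inactive summands. Since $\iota e_i\in E^z$, we have $\sum_i\|\Pi_{E^z}\Theta e_i\|^2\ge m-C\Delta$. On the other hand, $\|\Pi_{E^z}\Theta\|_{HS}^2\le\dim E^z\le m$. Hence $\sum_u\|\Pi_{E^z}k_u\|^2\le C\Delta$.

By Lemma \ref{active}, $B_*(z,\rho_1)$ contains at least $c\eps\rho_1^2$ active points on average. The mean number that violate one of the three displayed conditions is $\lesssim\theta^{-2}\eps^2\rho_1^3+\eps^{3/2}\rho_1^2\lesssim\eps^{1+\eta/2}\rho_1^2$. We discard them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $Y=\bigcup_zY_z$. For $Y'\subset Y$ put $\mathcal T(Y')=\sum_{u\in Y'}I_q(k_u^{\otimes q})$, and let $\mathcal T=\mathcal T(Y)$. Lemmas \ref{vectors} and \ref{loc}(b),(c) give, for $s\ge\rho_1$,
\begin{equation}\label{bessel}
\sum_{u\in Y\cap B_*(x,s)}\langle v,k_u\rangle^2\le C\frac s{\rho_1}\|v\|^2,\qquad\sum_{u\in Y}\langle v,k_u\rangle^6\le\sum_z\|\Pi_zv\|^6\le C\rho_1\|v\|^6 .
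\end{equation}
By Lemma \ref{loc}(d), $\|\Pi_{E_{u'}}k_u\|\le2\theta$ for $u\in Y$ and $u'\in\mathcal U\setminus\{u\}$. In particular $|\langle k_u,k_{u'}\rangle|\le3\theta$ for distinct $u,u'\in Y$. So, for $q$ large,
\begin{equation}\label{orth}
\sum_{u'\ne u}|\langle k_u,k_{u'}\rangle|^{q-1}\le C\rho_1(3\theta)^{q-7}\le1,\qquad\E[\mathcal T(Y')^2|f]\le C|Y'| .
\end{equation}
Thus $\|\mathcal T\|_2\le Cn$. Also $\mathcal T$ is orthogonal to polynomials of degree less than $q$ in $F$. It therefore suffices to prove that $\E[N\mathcal T]\ge c\eps n^2$.

Let $\Pi=\Pi_{x,s}$, and suppose that $\|\Pi k_u\|\le t$ for $u\in Y'$. Lemma \ref{loc}(d) gives $\sum_{u\in Y}\|\Pi k_u\|^6\le C\rho_1^2\sum_z\|\Pi\,\Pi_z\|^6\le C\rho_1^2s^2$. With \eqref{bessel}, we get
\begin{equation}\label{far}
\big\|\E[\mathcal T(Y')|f,\Pi g]\big\|_2^2=q!\,\E\sum_{u,u'\in Y'}\langle\Pi k_u,k_{u'}\rangle^q\le Ct^{q-6}\eps^{-3}s^2 .
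\end{equation}
We now estimate the terms of \eqref{split}.

\begin{itemize}
\item Scales $r>R$.
\end{itemize}
By \eqref{quasi} and \eqref{far} with $t=1$, we have $|\E[G_r(x)\mathcal T]|\le C\eps^{-3/2}r^{2-\delta}$. These scales contribute at most $C\eps^{-3/2}R^{-\delta}n^2\le C\eps^2n^2$.

\begin{itemize}
\item Two reductions for $\rho\le r\le R$.
\end{itemize}
Let $G$ be $G_r(x)$ or $G_r^\le(x)$, and let $\mathcal T_{x,r}=\mathcal T(Y\cap B_*(x,\eps^{-\eta}r))$. For the remaining $u\in Y$, Lemma \ref{loc}(d) gives $\|\Pi_{x,C_0r}k_u\|\le2\theta$. So \eqref{quasi} and \eqref{far} give $|\E[G(\mathcal T-\mathcal T_{x,r})]|\le\eps^2$ if $q$ is large.

Since $Y$ is $\eps^{-1/4}$-separated, \eqref{orth} and hypercontractivity give $|\mathcal T_{x,r}|\lesssim\eps^{1/4-\eta}r$ outside an event of negligible probability. Suppose that $|G'|\le\eps^{-C}$ and that $G'=G(\tilde F)$ on the event $\mathcal G$ of Lemma \ref{sur}. That lemma then yields
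\begin{equation}\label{replace}
|\E[G\,\mathcal T]-\E[G'\mathcal T_{x,r}]|\lesssim\eps^{5/4-\eta}r^2 .
\end{equation}
There are $O(L)$ scales, so these errors contribute $\lesssim\eps^{5/4-\eta}n^2$ in total.

\begin{itemize}
\item Scales $\rho<r\le R$.
\end{itemize}
For a loop $\gamma$ of $\tilde F$, let $a(\gamma)\in[0,C]$ be its weight in $G_r(x)$, and let $m(\gamma)$ be the number of supports $S_u$ that it meets. Loops with $m(\gamma)=0$ depend only on $f$, so their (truncated) total weight is orthogonal to $\mathcal T_{x,r}$. The total weight of the others is $\sum_m\sum_u\Phi_{u,m}$, where $m\le Cr^2$ is dyadic, $u\in\mathcal U\cap B_*(x,5r)$, and
\[
\Phi_{u,m}=\sum_{\gamma\text{ meets }S_u,\ m\le m(\gamma)<2m}\frac{a(\gamma)}{m(\gamma)} .
\]

Given $f$, we compute $\Phi_{u,m}$ as follows. Reveal $g_{u'}$ for $d_*(u,u')\le5$; this determines $\tilde F$ on $B_*(u,4)$. Follow each nodal strand that runs from $S_u$ out of this set, revealing $g_{u'}$ whenever a new support $S_{u'}$ is reached. Stop when the strand closes or has met $2m$ supports. On $\mathcal G$ the strands are regular and there are at most $L^C$ of them. If either property fails, we output $0$, and we redefine $\Phi_{u,m}$ as the output.

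Now $\Phi_{u,m}$ is determined by $\lesssim m$ adaptively chosen linear functionals of $g$, and $0\le\Phi_{u,m}\lesssim1/m$. On $\mathcal G$, the loops counted correspond to loops of $F$ of diameter at least $r/4$. Proposition \ref{cross} therefore gives $\E\sum_u\Phi_{u,m}^2\lesssim r^{1-\delta}/m$. The mean number of points $u$ is $\lesssim\eps r^2$. By \eqref{orth} and \eqref{bessel}, the kernel $A$ of $\mathcal T_{x,r}$ satisfies
\[
\|A\|_{(1)}^2\le2\sup_{\|v\|=1}\sum_{u\in Y\cap B_*(x,\eps^{-\eta}r)}\langle v,k_u\rangle^2\le C\eps^{1-2\eta}r .
\]
Lemma \ref{query}, applied conditionally on $f$, and the Cauchy--Schwarz inequality give
\[
\Big|\E\sum_u\Phi_{u,m}\mathcal T_{x,r}\Big|\lesssim(m\eps^{1-2\eta}r)^{1/2}(\eps r^2)^{1/2}(r^{1-\delta}/m)^{1/2}=\eps^{1-\eta}r^{2-\delta/2}.
\]
As $r\ge\eps^{-1/2}$, these scales contribute $\lesssim\eps^{1-\eta+\delta/4}n^2$.

\begin{itemize}
\item The term $G_\rho^\le$.
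\end{itemize}
Fix $x$. The points of $Y$ in $B_*(x,\rho_1)$, if there are any, belong to a single $Y_z$. On $\mathcal G$ we have
\[
G_\rho^\le(x;\tilde F)=\Psi+\sum_{u'\in\mathcal U_z\text{ active}}\Psi_{u'}(x),\qquad\Psi_{u'}(x)=\sum_{\gamma\in\mathcal L_{u'}}\phi_\rho(x,\gamma),
\]
where $\Psi$ is the weight of the remaining loops, truncated at $\eps^{-3}$. We take the right-hand side as $G'$ in \eqref{replace}. Given $f$, $\Psi$ is a function of $\Pi_{E^z}g$, and $\Psi_{u'}(x)$ is a function of $\Pi_{E_{u'}}g$. So the conditional covariance of $I_q(k_u^{\otimes q})$ with $\Psi$, or with $\Psi_{u'}(x)$ for $u'\ne u$, is $O(\eps^{-3}\theta^q)$. For $q$ large all these terms add up to $O(\eps^2)$.

The diagonal terms remain. The function $\Psi_u(x)$ vanishes unless $u\in B_*(x,\rho_1)$, and $\rho^{-2}\int\Psi_u(x)\,dx=n_u$. So they contribute
\[
\E\sum_{u\in Y}n_uI_q(k_u^{\otimes q})\ge(b_q-C\theta)\,\E|Y|\ge c\eps n^2 .
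\]
All other contributions are $O(\eps^{1+c}n^2)$. Taking $\eps$ small completes the proof.
\end{proof}

\section{The chaotic components of $N_n$}\label{S5}

Write $N[q]=I_q(A_q)$. The kernels $A_q$ are rotation invariant and vanish for odd $q$. The next result shows that only one of their operator norms can obstruct the Central Limit Theorem.

\begin{proposition}\label{norms}
For any weights, $\|A_4\|_{(2)}\le Cn$, and $\|A_q\|_{(k)}=o(n)$ for $q\ge6$ and $1\le k<q$. If $\max_\ell w_{n\ell}\to0$, then also $\|A_4\|_{(2)}=o(n)$.
\end{proposition}

\begin{proof}
Suppose that $A=\int_Sa(x)\,dx$, where $\|a(x)\|\le1$ and $a(x)=\Pi_x^{\otimes q}a(x)$ for projections $\Pi_x$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{flat}
\|A\|_{(k)}\le(\Lambda_k\Lambda_{q-k})^{1/2},\qquad\Lambda_k=\Big\|\int_S\Pi_x^{\otimes k}dx\Big\|,
\end{equation}
and $\Lambda_k$ decreases in $k$. For $\Pi_x=\Pi_{x,s}$, Lemma \ref{loc}(e) gives $\Lambda_1\le Cns$. Schur's test and Lemma \ref{loc}(d) give $\Lambda_3\le\sup_x\int\|\Pi_x\Pi_y\|^3dy\le Cs^3n^{1/2}$.

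So the term of index $s$ in Proposition \ref{dec} contributes at most $Cns^{-\delta}$ to $\|A_q\|_{(k)}$. If $q\ge6$, it also contributes at most $Csn^{3/4}$. Summing over dyadic $s$ proves the first two claims.

For the last claim it is now enough to treat $\int E_sG_r(x)\,dx$ for fixed $r$ and $s\ge C_0r$. Define a nonnegative operator by $\langle\mathcal C_xv,v\rangle=\|\Pi_{x,s}v\|^2_{W^{3,2}(B(x,s))}$, the Sobolev norm being that of the associated function on $S$. Its trace on $\HH_\ell$ is at most $Cw_{n\ell}$. Let $\Pi'_x$ be its spectral projection on $[\vartheta,\infty)$. By Schur's lemma,
\[
\int_S\Pi'_x\,dx\le\vartheta^{-1}\int_S\mathcal C_x\,dx\le C\vartheta^{-1}n\max_\ell w_{n\ell}\,I .
\]
By Taylor approximation, the eigenvalues of $\mathcal C_x$ beyond the first $CD^2$ have sum at most $Ce^{-D}$. So the sum of the eigenvalues below $\vartheta$ tends to zero with $\vartheta$, uniformly in $n$. This sum controls $\E\|(\Pi_{x,s}-\Pi'_x)f\|^2_{C^1(B(x,s))}$. Resampling that component and using \eqref{stab}, we get
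\[
\|E_sG_r(x)-\E[G_r(x)|\Pi'_xf]\|_2\le\epsilon(\vartheta),\qquad\lim_{\vartheta\to0}\epsilon(\vartheta)=0 .
\]
By \eqref{flat}, the norm in question is at most $Cn(\vartheta^{-1}\max_\ell w_{n\ell}+\epsilon(\vartheta))$. Let $n\to\infty$ and then $\vartheta\to0$.
\end{proof}

In the rest of this section $\beta_n=f_n$ and $\HH=\HH_n$. The symmetric operators on $\HH_n$ split under rotations into one copy of each representation of spin $J=0,2,\dots,2n$. So $A_4$ acts on the component of spin $J$, which has dimension $2J+1$, as a scalar $\alpha_{nJ}$. Since $N$ is unchanged when $f$ is multiplied by a constant, it is independent of $\|f\|$. This gives $N[2]=0$ and $\alpha_{n0}=0$; see \cite{GMPPS} for cancellations of this kind.

\begin{proposition}\label{eig}
The expansion \eqref{hess} holds, and $6\alpha_{nJ}/n\to\lambda_J$ for every even $J\ge2$.
\end{proposition}

\begin{proof}
We use the planar counterpart of Section \ref{S3}. The Hilbert space is now that of Hermitian functions on the unit circle, $K_x(\omega)=e^{i(x_1\cos\omega+x_2\sin\omega)}$, and $V_{0,s}$ consists of the trigonometric polynomials of degree at most $s$. Lemma \ref{reg}, Proposition \ref{cross}, \eqref{stab} and \eqref{quasi} hold with the same proofs. Let $\Gamma_s^\infty$ be the planar version of $\Gamma_s(0)$, and $a_s$ its fourth kernel.

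For a real $\pi$-periodic function $\phi$, let $M_s\phi$ be the operator of multiplication by $\phi$, compressed to $V_{0,s}$. Then $\|M_s\phi\|_{HS}^2\le Cs\|\phi\|_{L^2}^2$ and $\|a_s\|\le Cs^{1-\delta}$. So
\[
\mathcal H(\phi)=\sum_ss^{-2}\langle a_s,M_s\phi\otimes M_s\phi\rangle
\]
is a bounded quadratic form on $L^2$. It is rotation invariant, hence $\mathcal H(\phi)=\sum_{k\in2\mathbb Z}h_k|\hat\phi(k)|^2$ with $h_{-k}=h_k$.

\emph{The eigenvalues.} A unit vector of spin $J$ is $(2n+1)^{-1/2}\pi_{nJ}(-i\partial_\varphi/n)$. Here $\varphi$ is the longitude, and $\pi_{nJ}$ is the orthonormal polynomial of degree $J$ for the uniform probability on $\{m/n:|m|\le n\}$. We have $\pi_{nJ}\to\sqrt{2J+1}\,P_J$.

Fix a point of colatitude $\theta$, and use the harmonics with that pole as coordinates. In these coordinates $f$ converges locally to the random plane wave, so $\Gamma_s\to\Gamma_s^\infty$ in $L^2$ by \eqref{stab}. The matrix of $-i\partial_\varphi/n$ is tridiagonal, and converges entrywise to that of multiplication by $\sin\theta\cos\omega$. The area of $S$ is $n^2$ times that of $S^2$. Proposition \ref{dec} and dominated convergence therefore give
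\[
\frac{\alpha_{nJ}}n\longrightarrow\frac{2J+1}2\int_{S^2}\mathcal H\big(P_J(\sin\theta\cos\,\cdot\,)\big)\sin\theta\,d\theta\,d\varphi .
\]
By the addition theorem, the $k$-th Fourier coefficient of $P_J(\sin\theta\cos\omega)$ is $\frac{4\pi}{2J+1}Y_{Jk}(\theta,0)Y_{Jk}(\frac\pi2,0)$. Also $\frac{4\pi}{2J+1}Y_{Jk}(\frac\pi2,0)^2=p_{Jk}$. Hence
\begin{equation}\label{alpha}
6\alpha_{nJ}/n\longrightarrow12\pi\sum_{k\in2\mathbb Z,\ |k|\le J}p_{Jk}h_k .
\end{equation}
The case $J=0$ shows that $h_0=0$.

\emph{The Hessian.} Let $\phi=\cos k\omega$ with $k\ge2$ even, and let $F_t$ be the planar field defining $c_k(t)$. Choose a dyadic $\rho$ comparable to $t^{-2}$, small enough that $|t|\|M_{s_*}\phi\|_{HS}\le\frac12$ for $s_*=C_0\rho$. Form $F_t'$ by replacing the component of $F_t$ orthogonal to $V_{0,s_*}$ with an independent standard one. Both fields satisfy Lemma \ref{reg}. By Lemma \ref{loc}(a), they differ by $O(e^{-c\rho})$ on $B(0,5\rho)$.

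The field $F'_t$ has covariance operator $I+tM_{s_*}\phi$. For a function $X=\sum I_q(x_q)$ of $\Pi_{0,s}f$, with $s\le s_*$, Wick's formula gives
\[
\E X(F'_t)=\sum_{j\ge0}\frac{(2j)!}{2^jj!}\,t^j\langle x_{2j},(M_s\phi)^{\otimes j}\rangle .
\]
The $j$-th term is at most $\|X\|_2(|t|\|M_s\phi\|_{HS})^j$. In particular, the law of $F_t'$ has a density with respect to that of $F_0$ whose $L^2$ norm is at most $2$. So by Proposition \ref{cross} and Lemma \ref{flow}, the loops of $F_t$ of diameter above $\rho$ number $O(\rho^{-1-\delta})$ per unit area. By stationarity and \eqref{stab},
\[
c_k(t)=\sum_{r\le\rho}r^{-2}\E G_r(0;F_t)+O(\rho^{-1-\delta})=\sum_{s\le s_*}s^{-2}\E\Gamma_s^\infty(F'_t)+O(\rho^{-1-\delta}).
\]
We insert Wick's formula. The terms $j=1$ vanish by rotation invariance. The terms $j\ge3$ contribute at most $C\sum_{s\le s_*}|t|^3s^{1/2-\delta}=O(|t|^{2+2\delta})$. Completing the sums over $s$ for $j=0,2$ costs the same amount. Therefore
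\[
c_k(t)=c_k(0)+3t^2\mathcal H(\phi)+O(|t|^{2+2\delta}).
\]
As $\mathcal H(\phi)=h_k/2$, this is \eqref{hess} with $\nu_k=3h_k$. Then \eqref{alpha} becomes \eqref{lambda}.
\end{proof}

\section{Limit theorems for the number of nodal domains}\label{S6}

We first show that the chaoses of high order add only an independent Gaussian noise.

\begin{lemma}\label{tail}
For any sequence of weights and $0<h\le1/4$, we have $\E|Q_h(N)-\E Q_h(N)|\le Ch^c\sigma_n^2$.
\end{lemma}

\begin{proof}
Let $\Gamma(x)$ be a function of $\Pi_{x,s}f$ in a chaos of order $q\ge6$, with norm independent of $x$. By Lemma \ref{loc}(d), uniformly in $q$,
\begin{equation}\label{high}
\Big\|s^{-2}\int_S\Gamma(x)\,dx\Big\|_2^2\le s^{-4}\|\Gamma\|_2^2\iint\|\Pi_{x,s}\Pi_{y,s}\|^6dx\,dy\le Cn^2\|\Gamma\|_2^2 .
\end{equation}
The operator $\mathcal M=(I-T_{1/2})(I-4T_{1/2})(I-16T_{1/2})$ is bounded on every $L^p$ and preserves functions of $\Pi_{x,s}f$. It annihilates the chaoses of order $0,2,4$, and multiplies the $q$-th chaos by $1+O(2^{-q})$.

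Let $\hat\Gamma_s$ be $\Gamma_s$ truncated at $\pm s^{1-\delta/2}$. It is even, and Proposition \ref{dec} with $p$ large gives $\|\Gamma_s-\hat\Gamma_s\|_2\le C/s$. Put $s_0=h^{-c_1}$, with $c_1$ small, and
\[
X=\sum_{s\ge s_0}s^{-2}\int_S\mathcal M\hat\Gamma_s(x)\,dx .
\]
We have $|N-\mathcal MN|_h\le C\sqrt h\,\sigma_n$. Applying \eqref{high} in each chaos,
\[
|\mathcal MN-X|_h\le Cn\sum_{s<s_0}s^Ch^c+Cn\sum_{s\ge s_0}s^{-1}.
\]
Since $n\le C\sigma_n$ by Proposition \ref{lower}, we get $|N-X|_h\le Ch^c\sigma_n$. By the Cauchy--Schwarz inequality, $\E|Q_h(N)-Q_h(X)|\le Ch^c\sigma_n^2$ and $\E Q_h(X)\le C\sigma_n^2$.

Proposition \ref{QV} applies to $X$, with $a=(s,x)$, $V_a=V_{x,s}$ and $dm=Cs^{-1-\delta/2}dx$. By Lemma \ref{loc}(e) we may take $\Lambda=Cns_0^{-\delta/2}\le Ch^c\sigma_n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\eps$ be small and dyadic, and $t=1-\eps$. Let $Q$ be the quadratic variation of $\E[N|W_u]$ over $[t,1]$. Summing Lemma \ref{tail} over dyadic $h\le\eps/2$ gives $\E|Q-\E Q|\le C\eps^c\sigma_n^2$.

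By the Dambis--Dubins--Schwarz theorem, $N-\E[N|W_t]=W'(Q)$, where $W'$ is a Brownian motion independent of $W_t$ and $Q$ is a stopping time. Hence $\E|W'(Q)-W'(\E Q)|^2=\E|Q-\E Q|$. Also $\E[N|W_t]$ has the law of $T_{\sqrt t}N$. So $(N-\E N)/\sigma_n$ is within $C\eps^c$ in $L^2$ of a variable of unit variance distributed as
\begin{equation}\label{final}
\sum_{q\ge2}t^{q/2}\frac{N[q]}{\sigma_n}+\frac{\sqrt{\E Q}}{\sigma_n}\,\mathcal N,
\end{equation}
with $\mathcal N$ independent of $f$. The terms with $q>q_0$ have total norm at most $t^{q_0/2}$. It thus suffices to find the joint limit of finitely many chaotic components. In doing so we pass to subsequences on which all the variances converge.

\begin{itemize}
\item The Gaussian cases.
\end{itemize}
Suppose that $\max_\ell w_{n\ell}\to0$, or that $\sigma_n/n\to\infty$. By \eqref{schur} and Propositions \ref{lower} and \ref{norms}, $\|A_q\|_{(k)}=o(\sigma_n)$ for all $q\ge2$ and $1\le k<q$. By Proposition \ref{FMT}, the variable \eqref{final} converges to a standard Gaussian. Letting $\eps\to0$ proves Theorem \ref{T1} and Theorem \ref{T2}(i).

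\begin{itemize}
\item The case $\beta_n=f_n$ and $\sigma_n/n\to\sigma<\infty$.
\end{itemize}
Here $\sigma>0$ by Proposition \ref{lower}. We have $\sum_J(2J+1)\alpha_{nJ}^2=\|A_4\|^2\le Cn^2$, so Proposition \ref{eig} gives $\sum_J(2J+1)\lambda_J^2<\infty$.

Let $\Xi_{JM}$, $|M|\le J$, be an orthonormal basis of the symmetric operators of spin $J$. By Schur's lemma $\sum_M\Xi_{JM}^2=\frac{2J+1}{2n+1}I$, so $\|\Xi_{JM}\|_{(1)}\to0$. Put $\zeta_{JM}=I_2(\Xi_{JM})/\sqrt2$, and let $\Xi_{JM}\tilde\otimes\Xi_{JM}$ be the symmetrized square. The product formula gives, in $L^2$,
\[
I_4(\Xi_{JM}\tilde\otimes\Xi_{JM})=2(\zeta_{JM}^2-1)-4I_2(\Xi_{JM}^2)=2(\zeta_{JM}^2-1)+o(1).
\]
As an operator on $\HH^{\otimes2}$, $3\,\Xi_{JM}\tilde\otimes\Xi_{JM}$ is the projection on $\Xi_{JM}$ plus two terms of norm $\|\Xi_{JM}\|_{(1)}^2$. Let $J_n\to\infty$ slowly, and set
\[
A'=A_4-3\sum_{J\le J_n}\alpha_{nJ}\sum_M\Xi_{JM}\tilde\otimes\Xi_{JM}.
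\]
This tensor is rotation invariant, and $\|A'\|\le Cn$. So $\|A'\|_{(1)}=o(n)$ by \eqref{schur}, and $\|A'\|_{(2)}\le\sup_{J>J_n}|\alpha_{nJ}|+o(n)=o(n)$.

By Proposition \ref{FMT}, any finitely many of the variables $\zeta_{JM}$, $I_4(A')/n$ and $N[q]/n$, $q\ge6$, converge jointly to Gaussian variables. They are orthogonal, so the limits are independent. If $J_n$ grows slowly enough, the terms $J_0<J\le J_n$ contribute at most $C(\sum_{J>J_0}(2J+1)\lambda_J^2)^{1/2}+o(1)$ to $N[4]/n$ in $L^2$. Therefore $N[4]/n$ converges to
\[
\mathcal X=\sum_J\lambda_J\big(\chi^2_{2J+1}-(2J+1)\big)
\]
plus an independent Gaussian, and is asymptotically independent of the higher components.

Recall that $N[2]=0$. So \eqref{final} converges to $t^2\mathcal X/\sigma$ plus an independent Gaussian. The total variance of the limit is one, since second moments converge in each chaos by hypercontractivity. Letting $\eps\to0$ gives the stated limit, with $b^2=\sigma^2-\Var[\mathcal X]$. Finally $\Var[\mathcal X]\le\liminf n^{-2}\|N[4]\|_2^2$, so $b^2>0$ by Proposition \ref{lower}.
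\end{proof}

\end{document}
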